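\documentclass[a4paper,11pt]{amsproc}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title{Elementary abelian groups of fixed rank are CI-groups for all large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}
\newtheorem{defi}[lem]{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\m{\mathfrak{m}}
\def\ov{\overline}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\GL}{GL}
\newcommand{\sg}[1]{\langle {#1}\rangle}

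\begin{document}

\begin{abstract}
We study isomorphisms of Cayley graphs over the elementary abelian group $\Z_p^n$. Using Schur rings, we show that for every $n$ and all sufficiently large primes $p$, any two isomorphic Cayley digraphs over $\Z_p^n$ are isomorphic by a linear map. This was previously known for $n\le 5$. In the opposite direction, we construct Cayley graphs with rational spectrum for which the conclusion fails, whenever $p$ is odd and $n\ge 30\lceil(\log_2p)^{1/3}\rceil$. The previous general bound was $n\ge 2p+3$.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $H$ is a \emph{DCI-group} if, whenever two Cayley digraphs $\cay(H,S)$ and $\cay(H,S')$ are isomorphic, some automorphism of $H$ maps $S$ onto $S'$. It is a \emph{CI-group} if this holds for undirected Cayley graphs. The problem of finding these groups grew out of \'Ad\'am's conjecture on circulants \cite{Ada67}; see \cite{Li02} for a survey and \cite{Pal26,WQYG26} for recent work. For cyclic groups it was solved by Muzychuk \cite{Muz97} by means of Schur rings. Klin and Kov\'acs \cite{KliK12} used the same technique to describe the automorphism groups of the circulants with rational spectrum, and noted that two such circulants are isomorphic only if they are equal. In this paper we go from cyclic groups to groups of arbitrary rank.

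Babai and Frankl \cite{BabF78} showed that for $p\ge5$ the Sylow $p$-subgroups of a CI-group are elementary abelian, and asked whether every $\Z_p^n$ is a CI-group. The group $\Z_p^n$ is known to be a DCI-group for $n=1$ \cite{ElsT70}, $n=2$ \cite{God83}, $n=3$ \cite{AlsN99,Dob95}, $n=4$ \cite{HirM01,Mor15} and $n=5$ \cite{ConL98,FenK18}. On the other hand, Nowitz \cite{Now92} found that $\Z_2^6$ is not a CI-group. Muzychuk \cite{Muz03} gave counterexamples of rank $2p-1+\binom{2p-1}{p}$ for all odd $p$, and this rank was lowered to $4p-2$ by Spiga \cite{Spi07} and to $2p+3$ by Somlai \cite{Som11}. These results left open whether there is one rank in which counterexamples exist for all primes. To our knowledge, no group $\Z_p^n$ with $n\ge6$ was known to be a CI-group.

\medskip

The main theorem answers the question of Babai and Frankl affirmatively in every rank, apart from finitely many primes.

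\begin{thm}\label{thm:main}
For every $n$ there is a number $p_0(n)$ such that the following hold for all primes $p>p_0(n)$.
\begin{enumerate}[(i)]
\item $\Z_p^n$ is a DCI-group. More generally, if one permutation maps $\cay(\Z_p^n,S_i)$ onto $\cay(\Z_p^n,S_i')$ for all $i$ in some index set, then there is $L\in\GL(n,p)$ with $L(S_i)=S_i'$ for all $i$.
\item Any two regular elementary abelian subgroups of a $2$-closed permutation group $G$ of degree $p^n$ are conjugate in $G$.
\end{enumerate}
\end{thm}

Our second theorem shows that the exceptional primes reach much further than the known examples suggest. As in \cite{KliK12}, a graph is called \emph{rational} if its eigenvalues are rational.

\begin{thm}\label{thm:neg}
Let $p$ be an odd prime and $n\ge 30\lceil(\log_2p)^{1/3}\rceil$. Then there are isomorphic undirected rational graphs $\cay(\Z_p^n,S)$ and $\cay(\Z_p^n,S')$ such that no element of $\GL(n,p)$ maps $S$ onto $S'$. In particular, $\Z_p^n$ is not a CI-group.
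\end{thm}

Thus, if $\nu(p)$ denotes the largest $n$ for which $\Z_p^n$ is a CI-group, then
$$ \nu(p)\to\infty \quad\text{and}\quad \nu(p)=O\big((\log p)^{1/3}\big) \qquad (p\to\infty). $$
We illustrate each theorem by an example.

\begin{exm}\label{ex:one}
Here $n=3$. Let $C=\{(1,0,z)\mid z\in\Z_p\}$, $S=C\cup\{(0,1,0)\}$ and $S'=C\cup\{(0,1,1)\}$. For any function $\varphi\colon\Z_p\to\Z_p$, the map
$$ f(x,y,z)=(x,\,y,\,z+\varphi(x)+y) $$
is an isomorphism from $\cay(\Z_p^3,S)$ to $\cay(\Z_p^3,S')$. So is the linear map $(x,y,z)\mapsto(x,y,z+ax+y)$, for any $a$. We think of it as a derivative of $f$ at $0$. The entry $a$, which stands for the derivative of the arbitrary function $\varphi$, does not affect the image of $S$.
\end{exm}

\begin{exm}
Here $p=2^{61}-1$. By Theorem~\ref{thm:neg}, $\Z_p^{120}$ is not a CI-group, whereas $2p+3$ exceeds $4\cdot10^{18}$.
\end{exm}

As in \cite{KliP81,KliK12}, we work with the correspondence between overgroups of a regular group and Schur rings. We do not classify the Schur rings involved. Instead, we show that Example~\ref{ex:one} is typical. First, a suitably chosen isomorphism $f$ is a polynomial map of bounded degree on the section attached to each basic set $T$, and its derivative there carries $T$ into $f(T)$. Second, for large $p$, all these derivatives come from a single linear map. The second step lifts a configuration of vectors from $\Z_p$ to the $p$-adic integers. Configurations which do not lift modulo $p^2$ produce the graphs of Theorem~\ref{thm:neg}.

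Section~2 fixes notation and states the results we quote. Sections~3 and~4 carry out the first step and Section~5 the second. Theorem~\ref{thm:main} is proved in Section~6. Section~7, which is independent of Sections~3--6, proves Theorem~\ref{thm:neg}. Some consequences and questions are collected in Section~8, and Section~9 traces the origins of the ideas used.

\section{Preliminaries}

Throughout, $p$ is a prime, $\Z_p$ is the field with $p$ elements, and $V,V'$ are finite vector spaces over $\Z_p$.

\subsection{Permutation groups.}

Permutations act on the left. The orbits of $G\le\sym(V)$ on $V\times V$ are its \emph{$2$-orbits}, and $G$ is \emph{$2$-closed} if it contains every permutation which preserves each of them. We write $\rho_v$ for the translation $x\mapsto x+v$ and $V_R$ for the group of all translations. The group $V_R$ is its own centralizer in $\sym(V)$, and every $V_R$-invariant partition of $V$ consists of the cosets of a subspace.

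A \emph{$p$-overgroup} on $V$ is a $p$-group $P$ with $V_R\le P\le\sym(V)$. Then $P=V_RP_0$, where $P_0$ is the stabilizer of $0$. A bijection $f\colon V\to V'$ is \emph{$P$-admissible} if $f(0)=0$ and $fPf^{-1}\ge V'_R$.

\subsection{Cayley graphs and Schur rings.}

The digraph $\cay(V,S)$ has the arcs $(x,x+s)$ with $x\in V$, $s\in S$. Its connected components are the cosets of the span $\sg{S}$. Two vertices have the same out-neighbours exactly when they lie in one coset of the subspace
$$ \rad(S)=\{w\in V\mid S+w=S\}. $$
If $S\neq\emptyset$, then $\rad(S)\le\sg S$. We call $S$ \emph{reduced} if $\sg S=V$ and $\rad(S)=0$.

Let $P$ be a $p$-overgroup on $V$. The orbits of $P_0$ are the basic sets of a Schur ring, the transitivity module of $P_0$ (see \cite{Wie64}). We call them the \emph{basic sets of $P$}. The $2$-orbits of $P$ are the arc sets of the digraphs $\cay(V,T)$ with $T$ basic. Hence, if $f$ is $P$-admissible and $T$ is basic, then $f(T)$ is a basic set of $fPf^{-1}$, and $f$ is an isomorphism from $\cay(V,T)$ to $\cay(V',f(T))$.

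The next lemma is a form of Schur's theorem on multipliers.

\begin{lem}\label{lem:schur}
An isomorphism from $\cay(V,S)$ to $\cay(V',S')$ is also an isomorphism from $\cay(V,sS)$ to $\cay(V',sS')$, for every non-zero $s\in\Z_p$.
\end{lem}

\begin{proof}
It is enough to treat the case where $s$ is a prime $q\ne p$. The adjacency matrix of $\cay(V,S)$ is a sum of commuting translation matrices. So its $q$-th power is congruent modulo $q$ to the adjacency matrix of $\cay(V,qS)$, and likewise for $S'$.
\end{proof}

\subsection{Polynomial maps.}

In coordinates, a map $f\colon V\to V'$ is given by unique polynomials of degree less than $p$ in each variable. Their largest total degree is $\deg f$, with $\deg0=-1$. It is the least degree of any polynomial representation of $f$, and does not depend on the coordinates. For $u\in V$ put
$$ (\Delta_uf)(x)=f(x+u)-f(x),\qquad \partial_u=\lambda(\Delta_u),\quad\text{where}\quad \lambda(X)=\sum_{j=1}^{p-1}\frac{(-1)^{j-1}}{j}X^j. $$
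We use two elementary facts.
\begin{enumerate}[({P}1)]
\item If $\deg f\le D$, then $\Delta_u^{D+1}f=0$. If $D\ge0$ and $\deg\Delta_uf\le D-1$ for all $u$ in a spanning set of $V$, then $\deg f\le D$.
\item If $\deg f<p$, then $(\partial_uf)(0)$ is the coefficient of $s$ in the polynomial $f(su)$.
\end{enumerate}
The first follows by looking at the terms of highest degree. The second is the identity $\log(1+\Delta)=d/ds$ on polynomials of degree less than $p$.

Given a basis $e_1,\dots,e_d$ of $V$, put $V_i=\sg{e_1,\dots,e_i}$ and $V_0=0$. A permutation $g$ of $V$ is \emph{triangular} if $\Delta_{e_i}g$ takes its values in $e_i+V_{i-1}$ for every $i$. In that case
\begin{equation}\label{eq:tri}
g(x+w)\in g(x)+w+V_{i-1}\qquad(x\in V,\ w\in V_i),
\end{equation}
and the $i$-th coordinate of $g(x)$ is $x_i$ plus a function of $x_{i+1},\dots,x_d$. Back substitution shows that $\deg g^{-1}\le(\deg g)^{d}$.

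\begin{lem}\label{lem:flag}
Let $P$ be a $p$-overgroup on $V$ and let $f\colon V\to V'$ be $P$-admissible. There are bases $(e_i)$ of $V$ and $(e_i')$ of $V'$ such that all elements of $P$ are triangular, and $\Delta_{e_i}f$ takes its values in $e_i'+V'_{i-1}$ for every $i$.
\end{lem}

\begin{proof}
Let $V\ne0$. The centre of $P$ is non-trivial and centralizes $V_R$, so it contains some $\rho_{e_1}\ne1$. For the same reason the central element $f\rho_{e_1}f^{-1}$ of $fPf^{-1}$ is a translation $\rho_{e_1'}$. Thus $\Delta_{e_1}g=e_1$ for all $g\in P$, and $\Delta_{e_1}f=e_1'$. It follows that $P$ induces a $p$-overgroup on $V/\sg{e_1}$, and $f$ an admissible bijection onto $V'/\sg{e_1'}$. Now use induction on the dimension.
\end{proof}

Taking $f$ to be the identity, we see that every $p$-overgroup is triangular in some basis.

\subsection{Three classical theorems.}

\begin{thm}[Lazard \cite{Laz54}; see {\cite[Chapter 10]{Khu98}}]\label{thm:laz}
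A finite $p$-group $Q$ of nilpotency class $c<p$ carries the structure of a Lie ring in which the group product is given by the Baker--Campbell--Hausdorff formula, truncated after degree $c$. Subgroups are the same as Lie subrings, normal subgroups are the same as ideals, and the construction is compatible with quotients. Commuting elements satisfy $gh=g+h$.
\end{thm}

\begin{thm}[Hermann \cite{Her26}; see \cite{DriS84}]\label{thm:her}
For all $n,m,k$ there is $c$ with the following property. Let $K$ be any field and $d\le n$. If a homogeneous linear system over $K[t_1,\dots,t_d]$ has at most $m$ equations and at most $m$ unknowns, and its coefficients have degree at most $k$, then its module of solutions is generated by solutions of degree at most $c$.
\end{thm}

We denote the ring of $p$-adic integers by $\cO_p$.

\begin{thm}[Ax and Kochen \cite{AxK65}, Greenleaf \cite{Gre65}]\label{thm:ak}
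Fix a finite system of polynomial equations with integer coefficients. For all but finitely many primes $p$, each of its solutions over $\Z_p$ is the reduction of a solution over $\cO_p$.
\end{thm}

\section{Reduced basic sets}

In this section $1\le\dim V\le n$, $P$ is a $p$-overgroup on $V$, and $T$ is a reduced basic set of $P$. We are going to bound $\log_p|P|$ in terms of $n$. The first two lemmas strengthen the two conditions in the definition of a reduced set.

\begin{lem}\label{lem:hyp}
Every proper subspace of $V$ contains at most $(1-1/n)|T|$ elements of $T$.
\end{lem}

\begin{proof}
On complex functions on $V$ consider the operator
$$ (B\phi)(x)=\frac1{p|T|}\sum_{s\in\Z_p}\sum_{t\in T}\phi(x+st). $$
By Lemma~\ref{lem:schur} it commutes with $P$. For a linear form $\xi$ on $V$, the character $x\mapsto e^{2\pi i\xi(x)/p}$ is an eigenfunction of $B$ with eigenvalue $|T\cap\ker\xi|/|T|$. Let $\Xi$ be the set of forms for which this number exceeds $1-1/n$. The span $\mathcal E$ of the corresponding characters is a sum of eigenspaces of $B$, so it is $P$-invariant. Therefore
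$$ H=\{x\mid \phi(x)=\phi(0)\text{ for all }\phi\in\mathcal E\}=\bigcap_{\xi\in\Xi}\ker\xi $$
is $P_0$-invariant. Now $H$ is the intersection of at most $n$ of these kernels, and each kernel misses fewer than $|T|/n$ elements of $T$. So $H$ meets the orbit $T$, and hence contains it. Thus $H=V$ and $\Xi=\{0\}$.
\end{proof}

\begin{lem}\label{lem:shift}
If $p\ge(2n)^{2^n}$, then $|T\cap(T+w)|<|T|/n$ for all $w\ne0$.
\end{lem}

\begin{proof}
Put $\sigma(w)=|T\cap(T+w)|/|T|$. Since $T+w$ is the set of out-neighbours of $w$ in $\cay(V,T)$, the function $\sigma$ is constant on the orbits of $P_0$. Choose a basis $e_1,\dots,e_d$ in which $P$ is triangular. Let $\delta_j=2(2n)^{-2^j}$, so that $\delta_0=1/n$ and $\delta_{j+1}=\delta_j^2/2$.

Suppose the lemma fails. Take the largest $j<d$ for which some non-zero $w\in V_{d-j}$ has $\delta:=\sigma(w)\ge\delta_j$. If $P_0$ fixes $w$, then $T+w$ is $P_0$-invariant and meets $T$. This gives $T+w=T$, contrary to $\rad(T)=0$.

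So the orbit of $w$ contains $p$ distinct points $w_1,\dots,w_p$. By \eqref{eq:tri} they lie in $w+V_{d-j-1}$. Each set $X_a=T\cap(T+w_a)$ has size $\delta|T|$, and $p\delta\ge2$. The Cauchy--Schwarz inequality gives
$$ \sum_{a\ne b}|X_a\cap X_b|\ge(p^2\delta^2-p\delta)|T|\ge\tfrac12p^2\delta^2|T|. $$
Hence $\sigma(w_a-w_b)\ge|X_a\cap X_b|/|T|\ge\delta_{j+1}$ for some $a\neq b$. As $0\ne w_a-w_b\in V_{d-j-1}$, this contradicts the choice of $j$.
\end{proof}

\begin{lem}\label{lem:shear}
Let $p\ge(2n)^{2^n}$ and $Y\le V$. Let $\cK$ be the set of maps $h\colon V\to Y$ which are constant on the cosets of $Y$, and for which $x\mapsto x+h(x)$ belongs to $P$. Then $\deg h<n$ for all $h\in\cK$.
\end{lem}

\begin{proof}
Composition of these permutations corresponds to addition in $\cK$, so $\cK$ is a vector space. Since $V_R\le P$, it contains the constant maps into $Y$ and is invariant under translation of the argument. For $t\in T$ define the subspace
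$$ Y_t=\{h(t)-h(0)\mid h\in\cK\}. $$
For every $h\in\cK$, the map $\Delta_th$ lies in $\cK$ and takes its values in $Y_t$. Also $t+Y_t\subseteq T$, because $x\mapsto x+h(x)-h(0)$ belongs to $P_0$.

We show by induction on $\dim U$ that, if $h\in\cK$ takes its values in a subspace $U$, then $\deg h\le\dim U-1$. This is clear for $U=0$. Otherwise pick $0\ne w\in U$. If $w\in Y_t$, then $t\in T\cap(T-w)$. So by Lemma~\ref{lem:shift} more than $(1-1/n)|T|$ elements $t\in T$ satisfy $w\notin Y_t$, and by Lemma~\ref{lem:hyp} they span $V$. For each of them $\Delta_th$ takes its values in $U\cap Y_t\ne U$, and therefore has degree at most $\dim U-2$. Now apply (P1).
\end{proof}

\begin{prop}\label{prop:order}
There is an integer $C=C(n)$ such that $|P|\le p^C$ whenever $p\ge(2n)^{2^n}$.
\end{prop}

\begin{proof}
Let $A$ be a maximal abelian normal subgroup of $P$, and let $E=\{a\in A\mid a^p=1\}$. Then $E$ is normal in $P$, so its orbits are the cosets of a subspace $Y$. On each coset $E$ induces a regular elementary abelian group, of rank at most $n$.

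For $y\in Y$, conjugation by $\rho_y$ is a linear operator $\alpha_y$ on $E$. It also acts on each of the induced groups, and does so unipotently. As $E$ embeds in their product, $(\alpha_y-1)^n=0$. Hence the fixed space of $\alpha_y$ on any invariant subspace $E'$ has dimension at least $(\dim E')/n$. The operators $\alpha_y$ commute. Letting $y$ run through a basis of $Y$, we find that their common fixed space $E_1$ has $\dim E_1\ge(\dim E)/n^n$.

An element of $E_1$ acts on each coset of $Y$ as a translation. It therefore has the form $x\mapsto x+h(x)$ with $h\in\cK$. Lemma~\ref{lem:shear} gives $\dim E_1\le n\cdot n^n$, and so $\dim E\le n^{2n+1}$.

The exponent of $A$ is at most $p^n$. Thus $|A|\le p^a$ with $a=n^{2n+2}$, and $|\aut(A)|\le p^{a^2}$. A maximal abelian normal subgroup of a $p$-group is its own centralizer, whence $|P|\le p^{a+a^2}$.
\end{proof}

\section{From small groups to polynomial maps}

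We now turn the bound on the order into a bound on degrees.

\begin{lem}\label{lem:deg}
Let $h\colon V\to V'$ be a bijection such that $Q=\sg{V'_R,hV_Rh^{-1}}$ is a $p$-group of order at most $p^C$, where $1\le C<p$. Then $\deg h\le C^C$.
\end{lem}

\begin{proof}
Regard $Q$ as a Lie ring by Theorem~\ref{thm:laz}. The elements killed by $p$ form a subring containing the generators. So $Q$ is a vector space over $\Z_p$, and the group product is a polynomial map of degree at most $C$. We have $Q=V'_RQ_0$ as a group and $Q=V'_R\oplus Q_0$ as a vector space, where $Q_0$ is the stabilizer of $0$.

We claim that every non-trivial quotient $\ov Q$ of $Q$ has a non-trivial central element lying in the image $\ov V$ of $V'_R$ or in the image $\ov{Q}_0$ of $Q_0$. Write a non-trivial central element as $vy$ with $v\in\ov V$ and $y\in\ov Q_0$. If $y=1$, we are done. Otherwise $y$ centralizes the abelian group $\ov V$, so all its conjugates lie in $\ov Q_0$. They generate a non-trivial normal subgroup, and this meets the centre non-trivially. The claim follows.

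Consequently $Q$ has a basis $b_1,\dots,b_r$, chosen from $V'_R\cup Q_0$, such that each $N_j=\sg{b_1,\dots,b_j}$ is normal and $b_j$ is central modulo $N_{j-1}$. Define a permutation $\mu$ of $Q$ by
$$ \mu(v+y)=vy\qquad(v\in V'_R,\ y\in Q_0). $$
Adding $b_j$ to the argument adds $b_j$ to one of the two factors. By centrality, it adds $b_j$ to the value modulo $N_{j-1}$. So $\mu$ is triangular, and $\deg\mu^{-1}\le C^C$. Since $(vy)(0)=v(0)$, the evaluation map $g\mapsto g(0)$ from $Q$ to $V'$ is $\mu^{-1}$ followed by a linear map.

Finally, $x\mapsto h\rho_xh^{-1}$ is a homomorphism onto an abelian subgroup of $Q$, so it is linear. Composing it with evaluation gives $x\mapsto h(x+h^{-1}(0))$. Hence $\deg h\le C^C$.
\end{proof}

The next lemma replaces the fact that orbits of unipotent algebraic groups are closed.

\begin{lem}\label{lem:curve}
Let $\dim V\le n$, and let $Q$ be a $p$-group of permutations of $V$ which are triangular in a common basis and have degree at most $D$, where $D\ge1$. Let $\gamma\colon\Z_p\to V$ have degree at most $D$, and suppose that the points $\gamma(s)$, $s\ne0$, lie in one orbit $O$ of $Q$. If $p$ is large in terms of $n$ and $D$, then $\gamma(0)\in O$.
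\end{lem}

\begin{proof}
Put $N=(D+1)^n$ and assume $p-1>D(N+D)^n$. The coordinate functions of the elements of $Q$ span a space of dimension at most $N$. Each $g\in Q$ acts on it unipotently, by $g^*\phi=\phi\circ g$. So on this space
$$ (g^*)^a=\sum_{j<N}\binom aj(g^*-1)^j. $$
It follows that $g^p=1$, and that $(a,x)\mapsto g^a(x)$ has degree at most $N+D$.

Fix $t\in O$ and let $d=\dim V$. For $i=d,d-1,\dots,0$ we construct a map $\gamma_i\colon\Z_p\to t+V_i$ of degree at most $D(N+D)^{d-i}$ such that $\gamma_i(s)$ lies in the orbit of $\gamma(s)$ for every $s$. The case $i=0$ proves the lemma. Start with $\gamma_d=\gamma$. Given $\gamma_i$, let $a(s)$ be the $i$-th coordinate of $\gamma_i(s)-t$.

If $a(s)=0$ for all $s\ne0$, then also $a(0)=0$, because $\deg a<p-1$. In this case take $\gamma_{i-1}=\gamma_i$. Otherwise some $g\in Q$ maps $t$ into $t+be_i+V_{i-1}$ with $b\ne0$. By \eqref{eq:tri}, $g$ preserves $t+V_i$ and adds $b$ to the $i$-th coordinate of each of its points. Then take $\gamma_{i-1}(s)=g^{-a(s)/b}(\gamma_i(s))$.
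\end{proof}

\begin{cor}\label{cor:local}
For every $n$ there is $D=D(n)\ge1$ such that the following holds for all sufficiently large $p$. Let $\dim V\le n$, let $T$ be a reduced basic set of a $p$-overgroup $P$ on $V$, and let $f\colon V\to V'$ be $P$-admissible. Then
\begin{enumerate}[(i)]
\item $\deg f\le D$;
\item $(\partial_tf)(0)\in f(T)$ for all $t\in T$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume $V\ne0$. By Proposition~\ref{prop:order}, the group $P'=fPf^{-1}$ has order at most $p^C$. It contains $V'_R$ and $fV_Rf^{-1}$, and also $gV'_Rg^{-1}$ for every $g\in P'$. By Lemma~\ref{lem:deg}, $f$ and all elements of $P'$ have degree at most $D=C^C$. This gives (i).

As $f(0)=0$, we can write $f(st)=s\gamma(s)$ with a polynomial map $\gamma$ of degree less than $D$. By (P2), $\gamma(0)=(\partial_tf)(0)$. By Lemma~\ref{lem:schur}, $f(sT)=sf(T)$ for $s\neq0$, so $\gamma(s)\in f(T)$ for $s\ne0$. Now (ii) follows from Lemma~\ref{lem:curve}, applied to $P'_0$ and its orbit $f(T)$.
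\end{proof}

\section{Derivatives of arbitrary maps}

The operator $\partial_u$ does not depend linearly on $u$. Nevertheless, for large $p$, all the directional derivatives of a map which are taken along polynomial directions agree with one linear map.

\begin{thm}\label{thm:diff}
Let $p$ be large in terms of the positive integers $n$ and $k$, and let $V=\Z_p^n$. For every map $f\colon V\to V$ there is a linear map $L\colon V\to V$ with the following property. If $u\in V$, $W\le V$, and all values of $\Delta_u^kf$ lie in $W$, then
$$ Lu\in(\partial_uf)(0)+W. $$
\end{thm}

The proof takes place in a ring of power series. Fix $n,m,k$, and for $d\le n$ let
$$ \cS=\Z_p[t_1,\dots,t_d],\qquad \cR=\Z_p[[t_1,\dots,t_d]]. $$
Both rings have characteristic $p$. Let $\m$ be the maximal ideal of $\cR$. For a power series $y$, or a tuple of power series, $y_{(s)}$ denotes the homogeneous part of degree $s$.

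For $a=(a^{(1)},\dots,a^{(d)})\in\cO_p^d$ we identify the reduction $\bar a\in\Z_p^d$ with the linear form $\sum_j\bar a^{(j)}t_j$, and we put
$$ \eps(a)=\prod_{j=1}^d(1+t_j)^{a^{(j)}}-1\in\cR. $$
The $p$-adic powers make sense because $(1+t)^{p^r}=1+t^{p^r}$. We have $\eps(a)\equiv\bar a\pmod{\m^2}$. Since $\lambda(X+Y+XY)\equiv\lambda(X)+\lambda(Y)$ modulo terms of degree at least $p$, we also have
\begin{equation}\label{eq:log}
\lambda(\eps(a))\equiv\sum_{j=1}^d\bar a^{(j)}\lambda(t_j)\pmod{\m^p}.
\end{equation}

To a family $(a_i)_{i\in J}$ in $\cO_p^d$ with $|J|\le m$ we attach the modules
\begin{align*}
M_J&=\big\{\big(\tau(\bar a_i)+\eps(a_i)^kr_i\big)_{i\in J}\ \big|\ \tau\colon\Z_p^d\to\cR\text{ linear},\ r_i\in\cR\big\}\le\cR^J,\\
M_J^0&=\big\{\big(\tau(\bar a_i)+\bar a_i^{\,k}r_i\big)_{i\in J}\ \big|\ \tau\colon\Z_p^d\to\cS\text{ linear},\ r_i\in\cS\big\}\le\cS^J.
\end{align*}
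The second one is graded. Deleting the $j$-th entry maps $M_J$ onto $M_{J\setminus j}$, and $M^0_J$ onto $M^0_{J\setminus j}$. Every homogeneous element of $M_J^0$ of degree $s$ is congruent modulo $\m^{s+1}\cR^J$ to an element of $M_J$: choose $\tau$ and the $r_i$ homogeneous, and replace $\bar a_i^{\,k}$ by $\eps(a_i)^k$.

\begin{lem}\label{lem:glue}
There is $c=c(n,m,k)$, independent of $p$, with the following property. Suppose that the $\bar a_i$, $i\in J$, span $\Z_p^d$. Let $y\in\cS^J$ be homogeneous of degree at least $c$, and suppose that its restriction to $J\setminus j$ lies in $M^0_{J\setminus j}$ for every $j\in J$. Then $y\in M_J^0$.
\end{lem}

\begin{proof}
The tuples which satisfy the condition on restrictions form a graded submodule $N$ of $\cS^J$. It is a projection of the solution module of a linear system whose size is bounded in terms of $n$ and $m$, and whose coefficients have degree at most $k$. By Theorem~\ref{thm:her}, $N$ is generated by homogeneous elements of degree at most some $c_0(n,m,k)$.

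For each $j$, an element of $N$ differs from an element of $M_J^0$ only in the $j$-th entry. Hence $\bar a_j^{\,k}N\subseteq M_J^0$. Some $d$ of the $\bar a_j$ form a basis, so every form of degree at least $nk$ lies in the ideal generated by the $\bar a_j^{\,k}$. Thus $c=c_0+nk$ will do.
\end{proof}

Call the family $(a_i)$ \emph{faithful} if each subfamily has the same rank over the $p$-adic field $\Q_p$ as its reduction has over $\Z_p$.

\begin{lem}\label{lem:series}
Let $p>c(n,m,k)$ and let $(a_i)_{i\in J}$ be faithful. Then:
\begin{enumerate}[(i)]
\item if $y\in M_J\cap\m^s\cR^J$, then $y_{(s)}\in M_J^0$;
\item the tuple $\Lambda_J=\big(\lambda(\eps(a_i))\big)_{i\in J}$ belongs to $M_J$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $|J|$, for all $d\le n$ at once. There is nothing to prove if $J=\emptyset$ or $d=0$.

We first reduce to the case where the $\bar a_i$ span $\Z_p^d$. An element $g\in\GL(d,\cO_p)$ induces an automorphism of $\cR$ which sends $\eps(a)$ to $\eps(ga)$ for all $a$. On terms of lowest degree it acts by the linear substitution $\bar a\mapsto\ov{ga}$. So both statements are invariant under a change of basis of $\cO_p^d$.

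Choose members of the family whose reductions form a basis of the span of all the $\bar a_i$, say $d'$ of them, and extend them to a basis of $\cO_p^d$. By faithfulness, all the $a_i$ are now supported on the first $d'$ coordinates. Let $M'_J$ be the module which they define in the variables $t_1,\dots,t_{d'}$. Then $M'_J\subseteq M_J$, so (ii) for $d'$ implies (ii) for $d$. If $y\in M_J$ is expanded in monomials in $t_{d'+1},\dots,t_d$, then all coefficients lie in $M'_J$. Applying (i) for $d'$ to each coefficient gives (i) for $d$. So we may assume that the $\bar a_i$ span.

(i) Suppose first that $s<p$. Let $\theta$ be the automorphism of $\cR$ inverse to the substitution $t_j\mapsto\lambda(t_j)$. It does not change terms of lowest degree. The series $\eps(a)$ is a unit multiple of $\lambda(\eps(a))$, so \eqref{eq:log} gives $\theta(\eps(a))\in\bar a\cR+\m^p$. Hence $\theta(y)\in\cR M_J^0+\m^p\cR^J$. Since $M_J^0$ is graded, $y_{(s)}=\theta(y)_{(s)}\in M_J^0$.

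Suppose now that $s\ge p$. By the induction hypothesis, the restriction of $y_{(s)}$ to $J\setminus j$ lies in $M^0_{J\setminus j}$ for every $j$. As $s>c$, Lemma~\ref{lem:glue} gives $y_{(s)}\in M_J^0$.

(ii) We show that $\Lambda_J\in M_J+\m^s\cR^J$ for all $s\ge p$. For $s=p$ this follows from \eqref{eq:log}, whose right side is linear in $\bar a$. Suppose that $s\ge p$ and $y\in(\Lambda_J+M_J)\cap\m^s\cR^J$. By (ii) for $J\setminus j$, the restriction of $y$ lies in $M_{J\setminus j}$. By (i) for $J\setminus j$, the restriction of $y_{(s)}$ lies in $M^0_{J\setminus j}$. This holds for all $j$, so $y_{(s)}\in M_J^0$ by Lemma~\ref{lem:glue}. We can therefore subtract an element of $M_J$ from $y$ and obtain an element of $\m^{s+1}\cR^J$.

By Krull's intersection theorem, $\bigcap_s(M_J+\m^s\cR^J)=M_J$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
We have to solve the equations
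$$ \xi(Lu)=\xi\big((\partial_uf)(0)\big), $$
one for each vector $u$ and linear form $\xi$ with $\xi\circ\Delta_u^kf=0$. They are linear in the $n^2$ entries of $L$. An inconsistent linear system in $n^2$ unknowns has an inconsistent subsystem of at most $m=n^2+1$ equations. So it is enough to solve the equations belonging to any $m$ such pairs $(u_1,\xi_1),\dots,(u_m,\xi_m)$.

Apply Theorem~\ref{thm:ak} to each of the finitely many sets of minors of a generic $n\times m$ matrix. For large $p$ it shows that the matrix with columns $u_i$ has a lift to $\cO_p$ in which all vanishing minors still vanish. The columns $a_1,\dots,a_m$ of the lift form a faithful family.

Let $\cD$ be the commutative $\Z_p$-algebra of operators spanned by the translations of the argument, and let $e_1,\dots,e_n$ be the standard basis of $V$. Since $\Delta_{e_j}^p=0$, there is a homomorphism $\cR\to\cD$ with $t_j\mapsto\Delta_{e_j}$, where $d=n$. It sends $\eps(a_i)$ to $\Delta_{u_i}$. By Lemma~\ref{lem:series}(ii) we obtain a linear map $\tau\colon V\to\cD$ with
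$$ \tau(u_i)\in\partial_{u_i}+\cD\Delta_{u_i}^k\qquad(i=1,\dots,m). $$
The linear map $Lu=(\tau(u)f)(0)$ satisfies the $m$ equations.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Both parts of the theorem follow from the next statement.

\begin{prop}\label{prop:final}
Let $p$ be large in terms of $n$. Let $P$ be a $p$-overgroup on $V=\Z_p^n$, and let $f\colon V\to V$ be $P$-admissible. Then there is $L\in\GL(V)$ such that $L(T)=f(T)$ for every basic set $T$ of $P$.
\end{prop}

\begin{proof}
Take $D$ from Corollary~\ref{cor:local} and put $k=D+1\ge2$. Let $L$ be the linear map which Theorem~\ref{thm:diff} gives for $f$ and $k$.

Take bases $(e_i)$ and $(e_i')$ as in Lemma~\ref{lem:flag}. The values of $\Delta_{e_i}f$ lie in $e_i'+V'_{i-1}$, so those of $\Delta_{e_i}^jf$ lie in $V'_{i-1}$ for all $j\ge2$. Hence $Le_i\in e_i'+V'_{i-1}$, and $L$ is invertible.

Let $T$ be a basic set and $T'=f(T)$. Put
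$$ F=\sg T,\quad W=\rad(T),\quad F'=\sg{T'},\quad W'=\rad(T'). $$
The group $P$ permutes the cosets of $F$ and the cosets of $W$. So the stabilizer of the set $F$ in $P$ induces a $p$-overgroup $\ov P$ on $F/W$. The stabilizer of the set $W$ in $P$ is $\{\rho_w\mid w\in W\}P_0$. Therefore $T/W$ is a basic set of $\ov P$, and it is reduced by construction.

For $x\in V$ put $f_x(y)=f(x+y)-f(x)$. Like $f$, the map $f_x$ is $P$-admissible and is an isomorphism from $\cay(V,T)$ to $\cay(V,T')$. It maps $F$ onto $F'$ and cosets of $W$ onto cosets of $W'$. So it induces a bijection
$$ \bar f_x\colon F/W\to F'/W'. $$
For $v\in F'$ the permutation $f_x^{-1}\rho_vf_x$ lies in $P$ and stabilizes $F$. This shows that $\bar f_x$ is $\ov P$-admissible.

Let $t\in T$. By Corollary~\ref{cor:local}(i) and (P1),
$$ (\Delta_t^kf)(x)=(\Delta_t^kf_x)(0)\in W'\qquad\text{for all }x\in V. $$
The choice of $L$ now gives $Lt\in(\partial_tf)(0)+W'$. The vector $(\partial_tf)(0)$ is a linear combination of the vectors $f(st)\in F'$, and its class modulo $W'$ is $(\partial_{t+W}\bar f_0)(0)$. By Corollary~\ref{cor:local}(ii) this class lies in $T'/W'$. As $T'$ is a union of cosets of $W'$, we get $Lt\in T'$. Thus $L(T)\subseteq T'$, and the two sets have the same size.
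\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V=\Z_p^n$, with $p$ as in Proposition~\ref{prop:final}.

(i) Let $h$ be the given permutation and $G=\bigcap_i\aut(\cay(V,S_i))$. Then $G$ contains $V_R$ and $h^{-1}V_Rh$. Let $P$ be a Sylow $p$-subgroup of $G$ containing $V_R$, and choose $g\in G$ with $g^{-1}h^{-1}V_Rhg\le P$. Put $f=\rho_vhg$, where $v$ is chosen so that $f(0)=0$. Then $f$ is $P$-admissible and $f(S_i)=S_i'$ for all $i$. Each $S_i$ is a union of basic sets of $P$. So the map $L$ of Proposition~\ref{prop:final} satisfies $L(S_i)=S_i'$.

(ii) Identify the permuted set with $V$ so that one subgroup is $V_R$, and call the other $H$. After conjugation in $G$ we may assume that both lie in a $p$-subgroup $P$ of $G$. There is a permutation $f$ with $f(0)=0$ and $fHf^{-1}=V_R$, and it is $P$-admissible. Take $L$ from Proposition~\ref{prop:final}. Then $L^{-1}f$ preserves every $2$-orbit of $P$, hence every $2$-orbit of $G$. So $L^{-1}f$ lies in $G$, and it conjugates $H$ to $V_R$.
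\end{proof}

\section{Proof of Theorem~\ref{thm:neg}}

Section~5 relied on lifting a family of vectors. We now show that every failure to lift modulo $p^2$ destroys the CI-property.

\begin{defi}
A family $u_1,\dots,u_m$ in $U=\Z_p^r$ is \emph{liftable} if one can lift the $u_i$ to vectors $\wt u_i$ in $\wt U=\Z_{p^2}^r$, and all linear forms $\xi$ on $U$ to linear forms $\wt\xi\colon\wt U\to\Z_{p^2}$, so that $\xi(u_i)=0$ implies $\wt\xi(\wt u_i)=0$.
\end{defi}

\begin{lem}\label{lem:carry}
If $u_1,\dots,u_m$ is not liftable, then there are functions $h_i\colon U\to\Z_p$ and constants $c_i\in\Z_p$ such that
$$ \Delta_{u_i}h_i=c_i\ \text{ for all }i,\qquad \sum_ih_i(x)u_i=0\ \text{ for all }x,\qquad \sum_ic_i\ne0. $$
\end{lem}

\begin{proof}
Choose arbitrary lifts $\wt u_i$ and $\wt\xi$. For $\wt x\in\wt U$ write $\wt\xi(\wt x)=a+pb$ with $0\le a,b<p$, and put $g_\xi(\wt x)=b\in\Z_p$. If $\wt y$ reduces to $y$, then
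\begin{equation}\label{eq:digit}
\xi(y)=0\quad\Longrightarrow\quad g_\xi(\wt x+\wt y)=g_\xi(\wt x)+g_\xi(\wt y).
\end{equation}
All other lifts have the form $\wt u_i+py_i$ and $\wt\xi+p\eta_\xi$. So the linear system
$$ g_\xi(\wt u_i)+\xi(y_i)+\eta_\xi(u_i)=0\qquad(\text{for all $i,\xi$ with }\xi(u_i)=0), $$
in unknown vectors $y_i$ and forms $\eta_\xi$, is inconsistent over $\Z_p$. Hence there are coefficients $a_{i\xi}\in\Z_p$, equal to zero unless $\xi(u_i)=0$, such that
$$ \sum_\xi a_{i\xi}\,\xi=0\ \text{ for all }i,\qquad \sum_ia_{i\xi}u_i=0\ \text{ for all }\xi,\qquad \sum_{i,\xi}a_{i\xi}\,g_\xi(\wt u_i)\ne0. $$
Put $h_i=\sum_\xi a_{i\xi}g_\xi$ and $c_i=h_i(\wt u_i)$. Since $g_\xi(\wt x+p\wt y)=g_\xi(\wt x)+\xi(y)$, the first relation shows that $h_i$ is well defined on $U$. By \eqref{eq:digit}, $\Delta_{u_i}h_i=c_i$. The other two relations give the remaining assertions.
\end{proof}

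\begin{prop}\label{prop:graphs}
Suppose that $U=\Z_p^r$ is spanned by a family of $m$ vectors which is not liftable. Then the conclusion of Theorem~\ref{thm:neg} holds for every $n>m+r$.
\end{prop}

\begin{proof}
Deleting a vector which is a multiple of another member does not affect liftability. So we may assume that $u_1,\dots,u_m$ are non-zero and pairwise non-proportional. Take $h_i$ and $c_i$ from Lemma~\ref{lem:carry}, and let
$$ K=\Big\{w\in\Z_p^m\ \Big|\ \sum_iw_iu_i=0\Big\}. $$
Then $\dim K=m-r$, and $h=(h_1,\dots,h_m)$ maps $U$ into $K$. Let $V=U\oplus K\oplus Z$ with $\dim Z=n-m$. Consider the subspaces $W=K\oplus Z$ and
\begin{align*}
A_i&=\{(su_i,w,0)\mid s\in\Z_p,\ w\in K,\ w_i=0\},\\
A_i'&=\{(su_i,w,0)\mid s\in\Z_p,\ w\in K,\ w_i=sc_i\}.
\end{align*}
Put $S=(W\cup\bigcup_iA_i)\setminus\{0\}$ and $S'=(W\cup\bigcup_iA'_i)\setminus\{0\}$. These sets are invariant under all non-zero scalars. So their Cayley graphs are undirected, and their eigenvalues, being Galois-invariant character sums, are rational.

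The permutation $f(x,w,z)=(x,w+h(x),z)$ fixes each coset of $W$. As $h_i(x+su_i)-h_i(x)=sc_i$, two points differ by an element of $A_i$ exactly when their images differ by an element of $A_i'$. Thus $f$ is an isomorphism from $\cay(V,S)$ to $\cay(V,S')$.

Suppose that $L\in\GL(V)$ maps $S$ onto $S'$. The subspace $L(W)$ has dimension $n-r>m$, so it is not contained in $U\oplus K$. It is therefore spanned by its vectors outside $U\oplus K$. These lie in $S'$, hence in $W$, and so $L(W)=W$. It follows that
$$ L(U)=\{(x,Mx,M'x)\mid x\in U\} $$
for linear maps $M=(M_1,\dots,M_m)\colon U\to K$ and $M'\colon U\to Z$. We have $|L(U)\cap S'|=|U\cap S|=m(p-1)$, which forces $M_i(u_i)=c_i$ for every $i$. But $x\mapsto\sum_iM_i(x)u_i$ is the zero endomorphism of $U$, and its trace is $\sum_iM_i(u_i)=\sum_ic_i\ne0$. This is a contradiction.
\end{proof}

It remains to find a small family which is not liftable. We store the binary digits of $p$ in the pattern of vanishing minors of a matrix.

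\begin{prop}\label{prop:matrix}
Let $d\ge2$ and $p<2^{d^3}$. Then $\Z_p^{9d-3}$ is spanned by a family of $21d-9$ vectors which is not liftable.
\end{prop}

\begin{proof}
The indices $i,j,l$ run from $0$ to $d-1$. Write
$$ p=\sum_{i,j}b_{ij}\,2^{di+d^2j}=\alpha^{\top}B\beta,\qquad 0\le b_{ij}<2^d, $$
where $B=(b_{ij})$, $\alpha=(2^{di})_i$ and $\beta=(2^{d^2j})_j$. Let $\Omega$ consist of the $3d-3$ numbers $2^l,2^{dl},2^{d^2l}$ with $l\ge1$. Each $\omega\in\Omega\setminus\{2\}$ is a product $\omega'\omega''$ of two smaller members of $\Omega$. Form the block diagonal integer matrix with the blocks
$$ \begin{pmatrix}1&0&1\\0&1&1\\1&1&2\end{pmatrix},\qquad
\begin{pmatrix}1&\omega'\\ \omega''&\omega\end{pmatrix}\ \ (\omega\in\Omega\setminus\{2\}),\qquad
G=\begin{pmatrix}0&\alpha^\top&0&0\\0&I&B&E\\ \beta&0&I&0\\0&0&C&I\end{pmatrix}. $$
Here $G$ has block sizes $1,d,d,d$, all entries of $E$ are $1$, and $C_{lj}=2^l$. The resulting matrix is square of size $9d-4$. For each $\omega\in\Omega$ append a column with all entries $\omega$. Finally, add a border consisting of a column of ones and a row of ones. This gives a matrix $X$ with $9d-3$ rows and $12d-6$ columns. Our family consists of the standard basis and the columns of $X$ modulo $p$.

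Suppose it is liftable. After a change of basis congruent to the identity, the standard basis lifts to itself. The columns give a lift $\wt X$ of $X \bmod p$, and we claim that
\begin{equation}\label{eq:minor}
\text{if a minor of $X$ is divisible by $p$, then the same minor of $\wt X$ is zero.}
\end{equation}
Indeed, some non-zero form $\xi$ is supported on the rows of the minor and kills its columns. Then $\wt\xi$ is supported on the same rows, kills the lifted columns, and has a coefficient which is a unit. This proves \eqref{eq:minor}.

Scaling rows and columns by units preserves \eqref{eq:minor}, so we may assume that the border of $\wt X$ consists of ones. By \eqref{eq:minor}, zero entries lift to zero. The $2\times2$ minors which use the border show that equal entries of $X$ in one row, or in one column, have equal lifts. Hence the entries $1$ lift to $1$. Passing through the appended columns, we also see that all entries equal to $\omega\in\Omega$ have a common lift $\wt\omega$.

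The first block gives $\wt2=2$, and the $2\times2$ blocks then give $\wt\omega=\omega$ for all $\omega\in\Omega$. So every entry of $G$ outside $B$ lifts to its own residue modulo $p^2$.

Now write $b_{ij}=\sum_{l\in\Gamma}2^l$. In $G$ take row $i$ of the second block row, column $j$ of the third block column, and the rows and columns indexed by $\Gamma$ in the fourth. This minor equals $b_{ij}-\sum_{l\in\Gamma}2^l=0$. By \eqref{eq:minor}, $b_{ij}$ also lifts to its own residue.

Thus $G$ lifts to $G\bmod p^2$. Its leading minor of size $2d+1$ equals $\alpha^\top B\beta=p$, which contradicts \eqref{eq:minor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Put $d=\lceil(\log_2p)^{1/3}\rceil$. As $p$ is odd, $d\ge2$ and $p<2^{d^3}$. Propositions~\ref{prop:graphs} and~\ref{prop:matrix} give the required graphs for all $n>30d-12$.
\end{proof}

\section{Miscellany}

\subsection{CI-groups of prime power order.}

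By the theorem of Babai and Frankl quoted in the introduction, a CI-group of order $p^n$ with $p\ge5$ is elementary abelian. Theorem~\ref{thm:main} gives the converse for large $p$.

\begin{cor}
Fix $n$. For all sufficiently large primes $p$, the following are equivalent for a group $H$ of order $p^n$:
\begin{enumerate}[(i)]
\item $H$ is a CI-group.
\item $H$ is a DCI-group.
\item $H$ is elementary abelian.
\end{enumerate}
\end{cor}

\subsection{Block structures.}

In \cite{KliK12} rational circulants are studied through group block structures, which are systems of partitions into cosets. The partition of $V$ into the cosets of a subspace $A$ is described by $\cay(V,A)$. So for $p>p_0(n)$, if a permutation of $\Z_p^n$ carries the coset partitions of subspaces $A_i$ to those of subspaces $A_i'$, then a linear map does so too. The subspaces $W,A_i$ and $W,A_i'$ of Proposition~\ref{prop:graphs} show that this fails in the range of Theorem~\ref{thm:neg}.

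\subsection{The size of the exceptional primes.}

We have not estimated $p_0(n)$ from above. This would require, in particular, a quantitative form of Theorem~\ref{thm:ak}. Thus the proof does not decide whether $\Z_p^6$ is a CI-group for every odd $p$. From below, Theorem~\ref{thm:neg} and Bertrand's postulate give
$$ p_0(n)>2^{\lfloor n/30\rfloor^3-1}\qquad(n\ge60). $$
The true order of growth of $\nu(p)$ remains open.

\section{Historical digest}

\subsection{Schur rings and the isomorphism problem.}

The use of Schur rings for isomorphisms of Cayley graphs goes back to Klin and P\"oschel \cite{KliP81}. The link between the two parts of Theorem~\ref{thm:main} is Babai's criterion \cite{Bab77}. The reduction to transitivity modules of $p$-groups is standard, and is the starting point of \cite{HirM01,FenK18}. Those two papers are the closest predecessors of Theorem~\ref{thm:main}; they proceed by a detailed analysis of the Schur rings in the given rank. The sections $\sg T/\rad(T)$ come from the theory of Schur rings over cyclic groups \cite{LeuM96,EvdP02}.

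\subsection{Models from geometry and analysis.}

Lemma~\ref{lem:shear} is modelled on the criterion that a linear Lie algebra has finite type when its complexification contains no element of rank one; see \cite{Kob72} for the setting. Rescaling a polynomial map to reach its linear part is a familiar device in characteristic zero. Systems of difference equations along subgroups were studied by Austin \cite{Aus13}. The comparison of a system with its proper subsystems, and the appearance of solutions of cohomological origin, are themes of his work which recur in Lemmas~\ref{lem:glue} and~\ref{lem:carry}.

\subsection{Counterexamples.}

Isomorphisms of the form $(x,w)\mapsto(x,w+h(x))$, with connection sets made of cosets, are the basis of the examples of Muzychuk, Spiga and Somlai \cite{Muz03,Spi07,Som11}. Proposition~\ref{prop:graphs} follows their pattern. In those papers $h$ is an explicit polynomial map whose number of variables grows linearly with $p$. The new ingredient here is that $h$ is obtained from an obstruction to lifting modulo $p^2$. The encoding of arithmetic by linear dependences, used in Proposition~\ref{prop:matrix}, is the classical idea of von Staudt.

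\end{document}
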